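\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vir}{Vir}

\title{Every modular tensor category comes from\\ a vertex operator algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

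\begin{abstract}
For an arbitrary ribbon fusion category $\cC$ over $\C$, unitary or not, we construct a simple self-contragredient vertex operator algebra $V$ of CFT type whose modules of growth comparable to that of $V$ form a ribbon category equivalent to $\cC$. The algebra $V$ is not $C_2$-cofinite. The construction rests on a vanishing theorem of Kodaira type for the genus-zero local systems of $\cC$, uniform in the number of marked points. This theorem is deduced from a bound on their monodromy in terms of hyperbolic volume.
\end{abstract}

\section{Introduction}

The vertex operators attached to a rational lattice, and their relative and twisted versions, satisfy Jacobi identities containing multivalued factors ([DL1], [DL2]). These factors come from one-dimensional representations of braid groups. Intertwining operators for more general vertex operator algebras give representations of higher dimension [H1], which are organized by a braided tensor category [HLZ]. For a strongly rational vertex operator algebra this category is modular [H2]. The \emph{reconstruction problem} asks for the converse: can a given category be realized by vertex operators?

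The published answers concern particular families. Besides the categories coming from lattices and affine Lie algebras, these include the twisted doubles of finite groups ([EG], [Ri]), the Haagerup center and some of its relatives (see [DJX], [ER]), and the categories of type $\mathfrak{sl}_N$ [CGY]; see also [DLRW]. On the other hand, some non-unitary modular categories are not the module category of any strongly rational vertex operator algebra [VR]. A theorem valid for all modular categories must therefore use a larger class of algebras.

In this paper we prove such a theorem. For a vertex operator algebra $V$, let $\Rep^b(V)$ be the category of modules whose graded dimensions are bounded by those of $V$, up to a constant factor and a shift. If $V$ is $C_2$-cofinite and of CFT type, this is the usual module category. Our main result, Theorem \ref{main}, is that \emph{every ribbon fusion category over $\C$ is ribbon equivalent to $\Rep^b(V)$ for some simple self-contragredient vertex operator algebra $V$ of CFT type}. No unitarity or positivity is assumed, so the categories excluded in [VR] are covered. Our algebras are very large. They are not $C_2$-cofinite, and we do not solve the reconstruction problem within the class of rational algebras.

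We build $V$ from its correlation functions. At each step we need a section of a local system on $M_{0,n}$ with prescribed principal parts, and the weights of the fields must not depend on $n$. For a unitary local system the usual $L^2$ estimates provide such a section. In general there is no flat metric, and the rank grows exponentially with $n$. We show that the monodromy is nevertheless bounded by a fixed power of the exponential of the renormalized volume of a quasi-Fuchsian manifold. Since this volume is a potential for the Weil--Petersson metric, we obtain a vanishing theorem uniform in $n$ (Theorem \ref{vanish}).

Several ideas come from earlier work. Roitman [Ro] constructed vertex algebras from spaces of admissible rational functions, by dividing by the radical of an invariant form. Section 5 is a multivalued version of his framework. Detcherry and Kalfagianni [DK] bounded Turaev--Viro invariants by volume, and Kojima and McShane [KMc] applied renormalized volume to mapping tori. Poincar\'e series on infinite coverings are used much as in [Ko], and the proof of Lemma \ref{nef} follows a standard pattern (cf.\ [Fe]).

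Section 2 fixes the setting. In Section 3 we bound the monodromy, and in Section 4 we prove the vanishing theorem. Section 5 introduces universal intertwining operators, and Section 6 constructs the correlation functions. In Section 7 we pass to the quotient by the radical and characterize the products of two fields. The main theorem is proved in Section 8.

\section{The setting}

In this section we fix the data and recall some standard facts.

2.1. Let $\cC$ be a ribbon fusion category over $\C$. The letters $X,Y,Z$ denote simple objects, taken from a fixed set of representatives. The twists $\theta_X$ are roots of unity [Va]. We also fix a real number $c>1$.

2.2. The spaces $\Hom(Y,X_1\otimes\cdots\otimes X_r)$, placed over the real configurations $z_1>\cdots>z_r$, form a local system $E^Y(X_1,\dots,X_r)$ on the space of $r$ distinct points of $\C$. The braiding gives its monodromy and makes it equivariant under permutations [BK]. Where the points indexed by $S\subset I=\{1,\dots,r\}$ form a small cluster, associativity gives
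\begin{equation}\label{fact}
E^Y(X_I)=\bigoplus_Z E^Y(Z,X_{I\setminus S})\otimes E^Z(X_S).
\end{equation}
A \emph{section} will be a single-valued holomorphic section of moderate growth, that is, an algebraic section in the sense of [De]. We choose orientations so that a full counterclockwise rotation multiplies its coefficients in a flat frame by $\theta_Y/\prod\theta_{X_i}$.

2.3. Give the points rational \emph{weights} $\Delta_i$ with $e^{2\pi i\Delta_i}=\theta_{X_i}$, and set $\Delta_S=\sum_{i\in S}\Delta_i$. A section has \emph{level} $k$ if it is homogeneous of degree $k-\Delta_I$; then $e^{2\pi ik}=\theta_Y$. Substituting $z_i=w+\epsilon\zeta_i$ for $i\in S$ gives an expansion $\phi=\sum_k\epsilon^{k-\Delta_S}\phi_k$. We write $\ord_S\phi$ for the least $k$ which occurs.

2.4. Let $r\ge3$ and $n=r+1$. We identify the slice $z_1=0$, $z_2=1$ with $U=M_{0,n}$, the extra marked point being $\infty$. The boundary $\delta$ of $\bar U=\overline M_{0,n}$ has components $\delta_S$ for $S\subset I$, $2\le|S|<r$, with local equations $q_S$. We shall use the following facts (see [KM]). The class $\psi_i$ is the sum of the boundary divisors separating $i$ from any two other given points, and $\psi_i+\psi_j$ is the sum of those separating $i$ from $j$. The classes $\psi_i$ and $\psi_i-\delta_{\{i,j\}}$ are nef, and
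$$\kappa=K_{\bar U}+\delta=\sum\psi_i-\delta$$
is ample.

Let $E$ be the restriction of $E^Y(X_I)$ to $U$. Its local monodromies have finite order. For a real divisor $D=\sum b_S\delta_S$, let $\cE(D)$ be the locally free sheaf on $\bar U$ of sections whose coefficients in a flat frame are $O(\prod|q_S|^{-b_S})$. The translation-invariant sections of level $\Delta_\infty$ with $\ord_S\ge t(S)$ for all $\delta_S$ are the global sections of such a sheaf. Here $b_S=\Delta_S-t(S)$, with $\Delta_\infty-\Delta_I$ added if $S\supset\{1,2\}$. By the relations above,
\begin{equation}\label{class}
D\equiv\sum_{i\in I\cup\{\infty\}}\Delta_i\psi_i-\sum_St(S)\delta_S.
\end{equation}

2.5. Let $V$ be a vertex operator algebra. If a weak module $M$ is the sum of its generalized $L_0$-eigenspaces, let $M_{\le n}$ be the sum of those whose eigenvalue has real part at most $n$. We define $\Rep^b(V)$ to be the category of all such $M$ for which there is a constant $A$ with
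\begin{equation}\label{growth}
\dim M_{\le n}\le A\dim V_{\le n+A}\quad\text{for all }n.
\end{equation}

\begin{rem}
If $V$ is $C_2$-cofinite and of CFT type, every grading-restricted generalized module is spanned by the vectors $v_{(-1)}w$, with $v\in V$ and $w$ in a finite set (cf.\ [Li2]). Thus $\Rep^b(V)$ is then the category of all such modules.
\end{rem}

\section{Monodromy and hyperbolic volume}

Here we bound the monodromy of $E$. Let $\Gamma=\pi_1(U)$, and let $\cT$ be the universal covering of $U$, that is, Teichm\"uller space. Let $F\subset\cT$ be a fundamental domain which, outside a compact set, lies in finitely many sectors where the arguments of the $q_S$ are bounded. It has finite Weil--Petersson diameter.

\begin{prop}\label{volume}
There are constants $C_0,C_1>0$, depending only on $\cC$, and for each $n$ a smooth function $\nu$ on $\cT$, with the following properties.

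{\rm(a)} We have $dd^c\nu=\eta+dd^c\chi_0$, where $\chi_0$ is a bounded function on $U$ and $\eta$ is a smooth form on $\bar U$ of class $C_0(\kappa-\frac1{49}\sum\psi_i)$.

{\rm(b)} For each irreducible constituent $\rho$ of the monodromy of $E$ there is a constant $A$ such that
$$\|\rho(\gamma)^{\pm1}\|\le Ae^{C_1\nu(x)}\quad\text{for }\gamma\in\Gamma,\ x\in\gamma F.$$
\end{prop}

\begin{proof}
In this proof a constant is \emph{universal} if it is independent of $n$ and $\gamma$. Give the $n$ marked points the cone angle $2\pi/7$. The resulting hyperbolic orbifold has a characteristic covering by a closed surface $\Sigma$, with group $(\mathbb Z/7)^{n-1}$. This embeds $\cT$ holomorphically in the Teichm\"uller space of $\Sigma$. Choose $x_0\in F$ having a pants decomposition with all curves of length $1$, so that its systole has a universal lower bound. Let $\nu(x)$ be the renormalized volume of the quasi-Fuchsian manifold $\Sigma\times\mathbb R$ with conformal boundary $(x_0,x)$, divided by $7^{n-1}$.

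Up to a universal positive factor, renormalized volume is a K\"ahler potential for the Weil--Petersson metric ([TT], [KS]), and it is Lipschitz for this metric [Sc]. The Weil--Petersson form extends to the moduli space of stable curves as a current with continuous local potentials, whose class is a universal multiple of $\kappa_1$ [W]. The family of surfaces $\Sigma$ extends to a stable family over a finite covering of $\bar U$. By the Hurwitz formula, the pullback of $\kappa_1/7^{n-1}$ is the direct image of the square of $\omega+\frac67\sum\sigma_i$, where $\omega$ and the $\sigma_i$ are the dualizing class and the sections of the universal curve over $\bar U$. This direct image is $\kappa-\frac1{49}\sum\psi_i$, and (a) follows.

Regard $\gamma\in\Gamma$ as a pure braid, and let $\hat\gamma\subset S^2\times S^1$ be its closure, including the strand at $\infty$. We claim that $\hat\gamma$ is part of a link whose exterior has a triangulation with
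\begin{equation}\label{tetra}
\ell\le C\nu(\gamma x_0)+A_n
\end{equation}
tetrahedra, where $C$ is universal and $A_n$ depends only on $n$.

Consider the quasi-Fuchsian orbifold with conformal boundary $(x_0,\gamma x_0)$. Beyond a universal value $s_0$ of the distance parameter, each end is foliated by the Epstein surfaces of the hyperbolic metric at infinity, and these surfaces enclose the convex core. The metric of the end is given by an explicit formula in the hyperbolic metric and the Schwarzian derivative, and the latter is universally bounded by Nehari's theorem. The compact region $s\le s_0+1$ has volume $\nu(\gamma x_0)$, up to an error bounded in terms of $n$. (For these facts see [KS] and [BBB].)

Thus both collars $s_0\le s\le s_0+1$ are universally comparable, with all derivatives, to the product of the orbifold $x_0$ with an interval. Identify them, reversing the interval, and interpolate between their metrics. The result is a Riemannian orbifold with underlying space $S^2\times S^1$ and singular locus $\hat\gamma$. It is hyperbolic outside the collar and has universally bounded geometry in the collar.

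By the Margulis lemma, the singular locus has a tubular neighborhood of universal radius, and the sufficiently short closed geodesics have disjoint Margulis tubes. These tubes miss the collar by the choice of $x_0$. They miss the singular locus because an element of order $7$ in an elementary group with a loxodromic element shares its axis, while the singular arcs of the quasi-Fuchsian orbifold are not closed. Removing all these solid tori leaves a manifold with boundary whose geometry is universally bounded. As in the proof of the J\o rgensen--Thurston theorem [Th, \S5.11], a net gives a triangulation with at most a universal multiple of the volume as its number of tetrahedra. This proves (\ref{tetra}).

Let $\rho_E$ be the monodromy of $E$. The category $\cC$ is a full ribbon subcategory of its Drinfeld center, which is modular. Up to a root of unity, $\Tr\rho_E(\gamma^{\pm1})$ is the Reshetikhin--Turaev invariant, for the center, of $S^2\times S^1$ with the suitably colored and oriented link $\hat\gamma$. It is obtained by pairing the vector of our link exterior with the vectors of at most $\ell$ solid tori, with colored or empty cores.

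This topological field theory is the Turaev--Viro theory of $\cC$ [TV, Theorem 17.1]. A triangulated torus with more than one vertex has a vertex of degree at most six, which a bounded number of Pachner moves will remove. After adding $O(\ell)$ tetrahedra, we may therefore assume that every boundary torus has a one-vertex triangulation. The state sum now shows that the coordinates of the vector of the exterior have total absolute value at most $C'^{\,\ell}$, with $C'$ depending only on $\cC$. The gluing maps of the solid tori are arbitrary. But $SL_2(\mathbb Z)$ acts on the space of the torus through a finite group [NS], so their vectors lie in a fixed bounded set. With (\ref{tetra}) we obtain
$$|\Tr\rho_E(\gamma^{\pm1})|\le Ae^{C_1\nu(\gamma x_0)}.$$

By Burnside's theorem, the matrix coefficients of $\rho$ are linear combinations of finitely many functions $\gamma\mapsto\Tr\rho_E(\gamma\gamma_j)$. Since $\nu$ is Lipschitz, $\nu(\gamma\gamma_j^{\pm1}x_0)-\nu(x)$ is bounded for $x\in\gamma F$, uniformly in $\gamma$. This gives (b).
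\end{proof}

\section{A uniform vanishing theorem}

We now use Proposition \ref{volume} as a substitute for a flat metric.

\begin{theorem}\label{vanish}
There is a constant $\beta\ge3$, depending only on $\cC$, such that for all $n$ and all $X_1,\dots,X_{n-1},Y$,
$$H^1(\overline M_{0,n},\cE(D))=0\quad\text{whenever $D-\beta\kappa$ is nef.}$$
\end{theorem}

\begin{proof}
Take $\beta=2C_0C_1+3$. The functor $E\mapsto\cE(D)$ is exact, so we may replace $E$ by an irreducible constituent, with monodromy group $\Gamma'\subset GL(E_0)$. Let $\tilde U\to U$ be the corresponding covering, and write $F$ also for the image of $F$ in $\tilde U$. Call a subset of $\tilde U$ \emph{bounded} if finitely many translates of $F$ cover it. The local monodromy groups are finite. Hence each point of $\bar U$ has a neighborhood $O$ such that the components of the preimage of $O\cap U$ are bounded and have finite stabilizers. Let $\|q_S\|$ be the norm of the canonical section of $\mathcal O(\delta_S)$ for a smooth metric, and set $\|q\|=\prod\|q_S\|$.

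We first construct a function $u$ on $\tilde U$ such that:
\begin{itemize}
\item[(i)] $dd^cu\ge-\eta'$, with $\eta'$ smooth on $\bar U$ and of class $\kappa+2C_1[\eta]$;
\item[(ii)] $u\circ\gamma-u$ is bounded for each $\gamma\in\Gamma'$;
\item[(iii)] $e^{-u}=O(\|q\|^{-\epsilon})$ on bounded sets, for every $\epsilon>0$;
\item[(iv)] $\sum_{\gamma\in\Gamma'}\|\gamma^{-1}\|^2e^{u(\gamma x)}$ is bounded for $x\in F$.
\end{itemize}
Let $v(x)$ be the supremum of $2C_1(\chi_0-\nu)$ over the preimages of $x$ in $\cT$. By Proposition \ref{volume}, $dd^cv\ge-2C_1\eta$, and $\|\gamma^{-1}\|^2e^v$ is bounded on $\gamma F$, uniformly in $\gamma$. Also, $v$ is bounded below on bounded sets.

Let $K(x,y)$ be the Bergman kernel of the square-integrable holomorphic top forms on $\cT$, measured with a smooth metric on $K_{\bar U}+\delta$. Each point of $F$ is the center of a polydisc in $\cT$ of fixed radius, if we use $\log q_S$ as a coordinate in place of $q_S$. So $K(x,x)$ is bounded.

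For a lower bound, recall that the Bers embedding centered at $x$ identifies $\cT$ with a domain lying between a norm ball $B$ and $3B$. Near a point of $\bar U$ choose cross-ratios $f_j$ such that the forms $d\log f_j$ are a frame of the logarithmic cotangent bundle. They omit the values $0,1,\infty$. By the Schwarz lemma, the differential of $\log f_j$ at $x$ is therefore $O(1+|\log\|q\||)$ on $B$. Since $K(x,x)\ge1/{\rm vol}(3B)$, we get $K(x,x)^{-1}=O(\|q\|^{-\epsilon})$ for every $\epsilon>0$.

Let $\Omega\subset\cT$ be the preimage of a bounded set containing all the polydiscs above, and set $w(x)=\int_\Omega|K(x,y)|^2$. This is a function on $\tilde U$, and $dd^c\log w$ is bounded below by a smooth form of class $-\kappa$. By the reproducing property, $\sum_\gamma w(\gamma x)$ is at most a constant times $K(x,x)$. By the mean value inequality, $w(x)$ is at least a constant times $K(x,x)^2$ on $F$. Let $|\gamma|$ be a word length on $\Gamma'$, and choose $b>0$ so small that $\sum b^{|\gamma|}\|\gamma\|^2<\infty$. Then
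$$u(x)=\log\sum_{\gamma\in\Gamma'}b^{|\gamma|}(we^v)(\gamma x)$$
satisfies (i)--(iv).

Let $A^\bullet$ be the Dolbeault complex of $\cE(D)$. Let $A_c^\bullet$ be the complex of scalar forms on $\tilde U$ spanned by the products $f\alpha$ of the following kind: $\alpha$ is a smooth $(0,j)$-form on $\bar U$ supported in some $O$, and $f$ is a holomorphic function of growth $O(\prod|q_S|^{-b_S})$ on one component of the preimage of $O\cap U$, extended by zero. A partition of unity exhibits $A_c^j$ as a summand of a sum of modules induced from finite subgroups. So it is a projective $\C[\Gamma']$-module. The Poincar\'e series
$$\Theta(\alpha\otimes e)=\sum_\gamma\gamma^*\alpha\otimes\gamma^{-1}e$$
identifies the coinvariants of $A_c^\bullet\otimes E_0$ with $A^\bullet$.

For small $\epsilon>0$ set $\sigma=\prod\|q_S\|^{2(b_S-1+\epsilon)}$. A local holomorphic section belongs to $\cE(D)$ if and only if it is square-integrable with the weight $\sigma$. Let $A_u^\bullet$ be the complex of forms $\alpha$ on $\tilde U$ such that $\alpha$ and $\dbar\alpha$ are square-integrable with the weight $\sigma e^{-u}$, for a K\"ahler metric from $\bar U$. It is a complex of $\Gamma'$-modules by (ii), and it contains $A_c^\bullet$ by (iii). The manifold $\tilde U$ is Stein, and the class
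$$D-\kappa+\epsilon\delta-[\eta']$$
is ample. By (i) and the $L^2$ existence theorem [Dem], $A_u^\bullet$ is exact in positive degrees.

Projectivity and descending induction on $j$ now give equivariant maps $h:A_c^j\to A_u^{j-1}$ such that $\dbar h+h\dbar$ is the inclusion for $j\ge1$. By (iv) and the Cauchy--Schwarz inequality, $\Theta$ maps $A_u^\bullet\otimes E_0$ to forms on $U$ which are square-integrable with the weight $\sigma$. The map $\Theta h$ factors through the coinvariants. Hence every closed $\alpha\in A^1$ equals $\dbar f$ with $f$ square-integrable. Locally $f$ differs from a smooth section of $\cE(D)$ by a square-integrable holomorphic section, so $f\in A^0$.
\end{proof}

\begin{coro}\label{interp}
Let $D$ be as in {\rm(\ref{class})}, with $D-\beta\kappa$ nef. For each $S$ let $p_S$ be a translation-invariant section of level $\Delta_\infty$ defined near $\delta_S$. Suppose that near $\delta_S\cap\delta_{S'}$ the sections $p_S$ and $p_{S'}$ have the same terms of order $<t(S)$ along $S$ and $<t(S')$ along $S'$. Then there is a global translation-invariant section $\phi$ of level $\Delta_\infty$ with $\ord_S(\phi-p_S)\ge t(S)$ for all $S$.
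\end{coro}

\begin{proof}
Near a point of $\bar U$ the relevant $p_S$ are convergent Puiseux series. Add up the monomials which have order $<t(S)$ along at least one $S$, taking the coefficient from $p_S$. These local sections differ by sections of $\cE(D)$, and Theorem \ref{vanish} applies.
\end{proof}

The next lemma supplies the nef classes that we need.

\begin{lemma}\label{nef}
Attach numbers $\lambda_i\ge e^{\beta+3}$ to the $n$ marked points. For a nonempty proper set $S$ of marked points put $t(S)=\log\min(\lambda_S,\lambda_{S^c})$, where $\lambda_S=\sum_{i\in S}\lambda_i$. Then $\sum t(\{i\})\psi_i-\sum t(S)\delta_S-\beta\kappa$ is nef.
\end{lemma}

\begin{proof}
The class is $\sum t'(\{i\})\psi_i-\sum t'(S)\delta_S$, where $t'=t-\beta\ge3$. Its restriction to a boundary divisor is a sum of two classes of the same form. By induction it is enough to write it as an effective sum of boundary divisors.

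Call three points with the largest $\lambda_i$ heavy. For a heavy $i$, express $\psi_i$ using the other two heavy points. For any other $i$, average the three expressions using two heavy points. Label each boundary divisor by the side $S$ containing at most one heavy point. Let $a\in S$ be that point, or, if there is none, a point with the largest $\lambda_a$. The coefficient of $\delta_S$ is then at least $t'(\{a\})+|S|-1-t'(S)$. This is nonnegative because $t'(S)\le t'(\{a\})+\log|S|$.
\end{proof}

\section{Universal intertwining operators}

In this section we construct operators which satisfy the associativity and braiding relations of $\cC$. Their weight spaces are still infinite-dimensional.

A \emph{letter} $g$ is a symbol carrying a simple object $X_g$ and a weight $\Delta_g\ge\beta+3$ as in 2.3. We assume that only finitely many letters lie below any given weight. A \emph{type} $I$ is a finite multiset of letters, with one variable $z_i$ for each member. Its \emph{size} $\lambda(I)$ and its \emph{threshold} $\tau(I)$ are
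$$\lambda(I)=\sum_{g\in I}e^{\Delta_g},\qquad\tau(I)=\log\lambda(I).$$
Only finitely many types lie below any given size.

Consider the sections of $E^Y(X_I)$ which are symmetric in the variables of equal letters. Let $N^I(Y)$ consist of those with $\ord_S\ge0$, and $N^I_\tau(Y)$ of those with $\ord_S\ge\tau(S)$, for all $S\subset I$ with $|S|\ge2$. For $I=\emptyset$ both spaces are $\Hom(Y,\one)$. They are graded by level, and all levels in $N_\tau^I(Y)$ are at least $\tau(I)$.

Both spaces are modules over the ring $R_I$ of polynomials with the same symmetry. Pair with homogeneous sections of the dual local system which span its generic fiber, and multiply by a power of the discriminant. This gives an $R_I$-linear embedding
\begin{equation}\label{embed}
N^I(Y)\hookrightarrow\C[z_I]^{\oplus s}.
\end{equation}
In particular each level is finite-dimensional. For $I\ne\emptyset$, both spaces are free over the polynomial ring in the barycenter, on their translation-invariant parts.

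Let $P^I(Y)$ and $G^I(Y)$ be the graded duals of $N^I(Y)$ and $N^I_\tau(Y)$. We omit $I$ or $Y$ to indicate a direct sum. A subscript denotes the level, and a bar denotes the product over all levels. We identify a letter $g$ with evaluation at $0$ in $P^{\{g\}}$.

Let $a_j\in P^{I_j}(Y_j)$ and $\phi\in N^I(Y)$, where $I=\sum I_j$. Expand $\phi$ with the variables of $I_j$ near $z_j$, using (\ref{fact}), and apply the functionals $a_j$ to the coefficients. The result is a section of $E^Y(Y_1,\dots,Y_r)$, which we write as
\begin{equation}\label{prod}
\langle\phi,a_1(z_1)\cdots a_r(z_r)\rangle.
\end{equation}
For $\mu\in\Hom(Y_1\otimes Y_2,Y)$, let $\cY_\mu(a,z)b\in\bar P(Y)$ be the contraction of $a(z)b(0)$ with $\mu$. The expansions can be carried out in stages. Hence all products and iterates of the $\cY_\mu$ converge, in the usual regions, to the contractions of (\ref{prod}) with the corresponding composite morphisms. By the duality criteria of [FHL], $P(\one)$ is a vertex algebra, the $P(Y)$ are modules, and the $\cY_\mu$ are intertwining operators.

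These operators descend to $G$. By the definition of $\ord_S$, the kernel of $P^I\to G^I$ is spanned by the vectors
\begin{equation}\label{kernel}
\xi a,\qquad a\in P^S_k,\quad S\subset I,\quad k<\tau(S),
\end{equation}
where $\xi$ is a product of operators $L_{-1}$ and of modes of the letters of $I-S$.

Here $L_n$, for $n\ge-1$, acts on $P$ and $G$ as the transpose of $\sum(z_i^{n+1}\partial_i+(n+1)\Delta_iz_i^n)$. Induce to the Virasoro algebra with central charge $c$:
$$W=U(\Vir_{\le-2})\otimes P,\qquad\hat G=U(\Vir_{\le-2})\otimes G.$$
The products (\ref{prod}) are equivariant under polynomial vector fields. As a module for the vector fields with poles at the $z_j$, centrally extended, $W^{\otimes r}$ is induced from $P^{\otimes r}$. These vector fields also act on $\bar W$, by expansion at infinity. So the products extend uniquely to $W$, and uniqueness shows that their properties persist. The vector $L_{-2}\one$ is a conformal vector, and the letters are primary. The same holds for $\hat G$. The \emph{size} $\lambda(a)$ of $a\in W$ is the largest size of a type occurring in $a$.

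A \emph{system of correlation functions} is a family $\Phi$ of sections $\Phi_I\in N^I(\one)$ of level $0$, with $\Phi_\emptyset=1$, which are annihilated by $\sum(z_i^2\partial_i+2\Delta_iz_i)$. They are thus M\"obius invariant. We regard $\Phi$ as a functional on $W(\one)$ supported in level $0$.

Moving one letter $g$ to $\infty$ identifies M\"obius-invariant sections with translation-invariant sections of level $\Delta_g$ in the other variables. This uses the ribbon structure [BK]: moving $z_i$ around all the other points has monodromy $\theta_{X_i}^{-2}$, which matches the decay $z_i^{-2\Delta_i}$. Such a section has the same order along a set and along its complement.

As in [FHL] and [Li1], $\Phi$ defines an invariant pairing $(b,a)$ between $W(Y^*)$ and $W(Y)$. It is the value of $\Phi$ with $a$ at $0$ and $b$ at $\infty$, in the coordinate $1/z$. Different levels are orthogonal, $(L_nb,a)=(b,L_{-n}a)$, and the pairing is symmetric up to a nonzero factor depending on $Y$. Expanding with all the $z_j$ in one cluster shows that
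\begin{equation}\label{null}
(W^J,a)=0\quad\Longrightarrow\quad\Phi\bigl(a(z)b_1(z_1)\cdots b_r(z_r)\bigr)=0
\end{equation}
whenever the types of the $b_j$ add up to $J$.

\section{Correlation functions}

We shall choose the letters and $\Phi$ so that $W$, modulo the radical of the pairing, has the same graded dimension as $\hat G$.

For $I\ne\emptyset$ choose a graded subspace $B^I\subset P^I$ which maps isomorphically onto $G^I/L_{-1}G^I$. It is dual to the translation-invariant part of $N_\tau^I$. Set
$$B=U(\Vir_{\le-1})\Bigl(\C\one\oplus\bigoplus_IB^I\Bigr)\subset W.$$
Then $B\to\hat G$ is an isomorphism. The space $B_k$ is finite-dimensional, and its vectors have size at most $e^k$.

We define the letters of weight $k\ge\beta+3$ by induction on $k$. They are of three kinds.
\begin{itemize}
\item For each $I$ with $|I|\ge2$, each $Y$, and each $\phi$ in a basis of the translation-invariant part of $N^I_\tau(Y)_k$, there is a \emph{partner} $\phi^*$, with object $Y^*$.
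\item If $k$ is an integer, there are $k\dim B_{<k}$ \emph{test letters}, with object $\one$.
\item For each $Y\ne\one$, at one suitable weight, there is a pair $g_Y,g'_Y$, with objects $Y,Y^*$.
\end{itemize}
Only letters of weight $<k$ enter into these definitions. We impose the following conditions on $\Phi$.
\begin{itemize}
\item[(A)] Two letters have nonzero pairing exactly when they are $g_Y,g'_Y$ or are the same test letter.
\item[(B)] If $x$ is a test letter, then $(x,P^J)=0$ for $\lambda(J)<\lambda(x)$.
\item[(C)] The functional $(\phi^*,\cdot)$ equals $\phi$ on $P^I$, and vanishes on all other $P^J$ with $\lambda(J)\le\lambda(I)$.
\item[(D)] Suppose the pairing on $B_k$ is nondegenerate, and let $\pi:W_k\to B_k$ be the orthogonal projection. Then $(b,a)=(\pi b,\pi a)$ for $a\in P^I_k$ and $b\in P^J_k$ with $\lambda(I),\lambda(J)>e^k$.
\end{itemize}

\begin{lemma}\label{range}
Suppose that {\rm(A)--(D)} hold whenever the two arguments have total size $<\Lambda$. If $2e^k<\Lambda$, then the pairing on $B_k$ is nondegenerate, and $(b,a)=(\pi b,\pi a)$ for all $a,b\in W_k$ with
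\begin{equation}\label{inrange}
\max(\lambda(a),e^k)+\max(\lambda(b),e^k)<\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $k$. Let $D_k=\sum_{n>0}L_{-n}B_{k-n}$. For $j<k$ let $H_j$ be the orthogonal complement of $D_j$ in $B_j$. We include in the induction the statement that $D_j$ is nondegenerate, so that $B_j=D_j\oplus H_j$.

If $h\in H_j$ and $n>0$, then $\pi L_nh=0$. So $L_nh$ is orthogonal to every vector of size at most $e^k$, and the pairing on $D_k$ can be computed as if the $H_j$ were primary. It is thus an orthogonal sum of Shapovalov forms, for the vacuum module and for Verma modules of positive lowest weight. These are nondegenerate because $c>1$.

Now $B_k$ is the direct sum of four spaces: $D_k$, the sum of the $B^I_k$ with $|I|\ge2$, the span of the partners, and the span of the other letters. (For $k=0$ it is $\C\one$.) Take a vector in the radical. By (C), the partners pair with the second space by an invertible triangular matrix, and they are orthogonal to the other three. So the second component vanishes. Pairing with $D_k$, then with the other letters, and then with the second space shows that the remaining components vanish. This proves nondegeneracy.

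Fix $s\ge e^k$ with $s+e^k<\Lambda$. Call a vector of level $k$ negligible if it is orthogonal to all vectors of size $<\Lambda-s$. If $a=L_{-n}a'$ with $n>0$ and $\lambda(a')\le s$, then $L_{-n}(a'-\pi a')$ is negligible by induction, and $L_{-n}\pi a'\in B_k$.

Next let $a\in P^I_k$ with $\lambda(I)\le e^k$. Modulo $B_k$, it is a sum of vectors $\xi a'$ as in (\ref{kernel}), with $a'$ of level $<k$. By induction and (\ref{null}), $\xi(a'-\pi a')$ is negligible, and $\xi\pi a'$ has smaller size than $a$. By a second induction, on the size, $a$ lies in $B_k$ modulo negligible vectors.

The required formula follows whenever $a$ or $b$ is of one of these two kinds. The remaining case is (D).
\end{proof}

\begin{prop}\label{exist}
There is a system of correlation functions satisfying {\rm(A)--(D)}.
\end{prop}

\begin{proof}
We define $\Phi_I$ by induction on $\Lambda=\lambda(I)$. Suppose first that it is prescribed by (A)--(C), with $I=g+J$. Condition (D) concerns $a\in P^S_k$ with $S\subset J$ and $k<\tau(S)$. We have $(b,a)=0$, since $\ord_S\Phi_I\ge\tau(S)$. We also have $(\pi b,\pi a)=(b,\pi a)=0$, since $\Phi_{g+J'}=0$ for $\lambda(J')<\lambda(J)$. So (D) holds. If $|I|\le3$, condition (D) is empty, and we take $\Phi_I=0$ unless it is prescribed.

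In the remaining cases, label the members $g_0,\dots,g_r$ of $I$ and place $g_0$ at $\infty$. Put $t(S)=\min(\tau(S),\tau(I-S))$. By Lemma \ref{nef} and the nefness of the $\psi_i$, the class (\ref{class}) satisfies the hypothesis of Corollary \ref{interp}.

Let $S\subset\{1,\dots,r\}$ and $a\in P^S_k$, with $k<t(S)$. A \emph{reduction} of $a$ is a vector $a^\flat\in W_k$ of size $<\lambda(S)$ with $\pi a^\flat=\pi a$. For example, $\pi a$ is one. Lemma \ref{range} and (\ref{null}) give three facts:
\begin{itemize}
\item[(1)] The correlation functions of $a^\flat$ with the letters of $I-S$ do not depend on the reduction.
\item[(2)] The vectors $a$ and $a^\flat$ have the same correlation functions with any vectors of total size $<\Lambda-\lambda(S)$.
\item[(3)] Let $S\subset S'$, and let $\xi$ be a product of operators $L_{\pm1}$ and of modes of the letters of $S'-S$. If $\xi a$ has level $k'<t(S')$, then $\xi a^\flat$ is a reduction of $\xi a$.
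\end{itemize}
Fact (3) follows from (2), because $\lambda(S')+e^{k'}<\Lambda$.

Let $w$ be the barycenter of $z_S$. Let $\phi^\alpha$ be a basis of the translation-invariant part of $N^S$ in levels $<t(S)$, and let $a_\alpha\in P^S$ be the dual vectors which annihilate $wN^S$. Near $\delta_S$ define
$$p_S=\sum_\alpha\phi^\alpha(z_S)\,\Bigl(g_0,\ a_\alpha^\flat(w)\prod_{i\notin S}g_i(z_i)\Bigr).$$
This involves only correlation functions already constructed. Differentiating in $w$ and using (3), we see that for every $a\in P^S$ of level $<t(S)$, applying $a$ to $p_S$ gives the correlation function of $a^\flat$.

We check compatibility. If $S$ and $S'$ are disjoint, apply $a\in P^S$ and $a'\in P^{S'}$ to $p_S$ or to $p_{S'}$. By (2), both results equal the correlation function of $a^\flat$ and $a'^\flat$. If $S\subset S'$, the terms to be compared are detected by the vectors $\xi a$ in (3). From $p_S$ we get the correlation function of $\xi a^\flat$, and from $p_{S'}$ that of $(\xi a)^\flat$. These agree by (1) and (3).

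Corollary \ref{interp} now gives a section with these principal parts, and hence a M\"obius-invariant section in all $r+1$ variables. Its orders are nonnegative. Applying $a$ to it gives the correlation function of $a^\flat$ when $g_0$ is at $\infty$. The same holds for all $L_1^ja$ and $L_1^ja^\flat$, by (3), and hence for every position of $g_0$. This is (D) for the partition $S$, $I-S$. Condition (D) is symmetric in the two sides, so it holds for every partition of the labeled points. We obtain $\Phi_I$ by averaging over permutations of equal letters.
\end{proof}

\section{Products of two fields}

Fix $\Phi$ as in Proposition \ref{exist}. Let $M_Y$ be the quotient of $W(Y)$ by the radical of the pairing, and set
$$V=M_{\one}.$$
By (\ref{null}), all products descend to the $M_Y$. By Lemma \ref{range}, $B(Y)\to M_Y$ is an isomorphism. Thus $V$ is a vertex operator algebra of CFT type with central charge $c$. The $M_Y$ are nonzero ordinary modules, and $M_Y'\cong M_{Y^*}$.

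In the quotient, each vector $\xi a$ in (\ref{kernel}) equals $\xi\pi a$, which has smaller size. Hence the graded object associated with the filtration by size is
\begin{equation}\label{gr}
\operatorname{gr}M_Y=\hat G(Y),
\end{equation}
compatibly with products.

\begin{lemma}\label{inj}
The map
$$\bigoplus_{X,X'}M_X\otimes M_{X'}\otimes\Hom(X\otimes X',Y)\longrightarrow\bar M_Y,\qquad a\otimes b\otimes\mu\mapsto\cY_\mu(a,1)b,$$
is injective. The modules $M_Y$ are irreducible and pairwise nonisomorphic.
\end{lemma}

\begin{proof}
Suppose that $\sum\cY_{\mu_j}(a_j,1)b_j=0$, with $a_j$ and $b_j$ homogeneous. For all $a',b'$ we then have
$$\sum_j(1\otimes\mu_j\otimes1)\circ\Phi\bigl(a'(y)a_j(1)b_j(0)b'(y')\bigr)=0$$
when $y$ and $-y'$ are large, and hence for all $y>1$, $y'<0$. Let $y\to1$ and $y'\to0$. The most singular monomials come from the $j$ with $\wt a_j+\wt b_j$ maximal, and from the vacuum components of both products. Their coefficients are
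$$\sum_j(1\otimes\mu_j\otimes1)\circ\bigl(\Phi(a'(1)a_j(0))\otimes\Phi(b_j(1)b'(0))\bigr),$$
summed over the $j$ with given objects and weights. By the rigidity of $\cC$ and the nondegeneracy of the pairing, the corresponding part of $\sum a_j\otimes b_j\otimes\mu_j$ vanishes. This proves injectivity.

By M\"obius invariance, the $V$-valued intertwining operator on $M_X\otimes M_X'$ is the one obtained from the module structure of $M_X$ by the $S_3$-symmetry of [FHL]. For a submodule $N$, it vanishes on $N\otimes N^\perp$. An isomorphism between two different $M_X$ would also give a nonzero element of the kernel. The second statement follows.
\end{proof}

We call the elements of the image of this map \emph{two-point vectors}. We shall recognize them by means of the test letters.

\begin{lemma}\label{poles}
Let $x$ be a test letter of weight $m$.

{\rm(a)} If $a\in M_Y$ is homogeneous and $m$ is large enough, then $x_{(n)}a=0$ for $n\ge\wt a$.

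{\rm(b)} If $I\ne\emptyset$, $0\ne g\in G^I$ and $e^m\ge\lambda(I)$, then $x_{(n)}g\ne0$ for some $n\ge\tau(I)-4$.
\end{lemma}

\begin{proof}
In (a), the vector $x_{(n)}a$ has level at most $m-1$. By (B), it is orthogonal to $B$ once $\lambda(a)+e^{m-1}<e^m$.

For (b), note that $[L_1,x_{(n)}]$ is a multiple of $x_{(n+1)}$. So we may assume that $g$ is homogeneous, of level $k$, and that $L_1g=0$. Since $G^I$ has positive levels, $g\notin L_{-1}G^I$. Choose a translation-invariant $\phi\in N_\tau^I$ of level $k$ with $\langle\phi,g\rangle\ne0$.

Let $l=\lfloor\tau(I)\rfloor-2$, and let $y$ be the variable of $x$. It is enough to find $\chi\in N_\tau^{x+I}$ with
$$\ord_I\bigl(\chi-(y-z_1)^{-l}\phi(z_I)\bigr)\ge k+1,$$
for then $\langle\chi,x_{(l-1)}g\rangle=\langle\phi,g\rangle$. If $|I|=1$, take $\chi=(y-z_1)^{-l}\phi$.

Otherwise we apply Corollary \ref{interp} to the points $x+I$, with $\Delta_\infty=m+k-l$. Take $p_I=(y-z_1)^{-l}\phi$ and $t(I)=k+1$, and take $p_S=0$ and $t(S)=\tau(S)$ for the other $S$. These data are compatible because $\phi\in N^I_\tau$. The class $D-\beta\kappa$ is that of Lemma \ref{nef}, with $\lambda_\infty=\lambda(x+I)$, plus
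$$\bigl(\Delta_\infty-\tau(x+I)\bigr)\psi_\infty-\bigl(k+1-\tau(I)\bigr)\delta_I.$$
Since $\tau(x+I)\le m+1$, the first coefficient is at least the second, which is positive. This class is therefore nef, as $\delta_I=\delta_{\{x,\infty\}}$. Symmetrizing the resulting section gives $\chi$.
\end{proof}

For a polynomial $p=\sum p_ny^n$, write $x[p]=\sum p_nx_{(n)}$. Let $\mathfrak p_K$ be the ideal of $\C[y]$ generated by $y^K(y-1)^K$.

\begin{prop}\label{two}
A vector $\Psi\in\bar M_Y$ is a two-point vector if and only if there is an integer $K\ge1$ with the following property: for infinitely many $m$, some nonzero linear combination $x$ of test letters of weight $m$ satisfies $x[\mathfrak p_K]\Psi=0$.
\end{prop}

\begin{proof}
By Lemma \ref{poles}(a) and the commutator formula, a two-point vector has this property, with every $x$ of large weight. Conversely, let $\Psi=\sum u_k$ have the property. Then
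\begin{equation}\label{rec}
\sum_{j=0}^K(-1)^j\binom Kj x_{(n-j)}u_{k-j}=0\quad\text{for }n\ge2K.
\end{equation}
In (\ref{gr}), different test letters contribute to different types. So there we may take $x$ to be a single letter, as heavy as we wish. We filter $\hat G^I$ by the number of factors $L_{-j}$, $j\ge2$, which we call the \emph{degree}. Leading terms are polynomials in commuting symbols $T_j$ of the $L_{-j}$, with coefficients in $G^I$. We have
\begin{equation}\label{comm}
[x_{(n)},L_{-j}]=\bigl((m-1)(j-1)+n\bigr)x_{(n-j)}.
\end{equation}

\emph{Step 1. The sizes of the $u_k$ are bounded.} Suppose that $u_k$ has larger size than all its predecessors. By (\ref{rec}), its symbol in $\hat G$ is annihilated by $x_{(n)}$ for $n\ge2K$. By (\ref{comm}), so are the coefficients of its leading term. Lemma \ref{poles}(b) gives $\log\lambda(u_k)<2K+4$.

Let $I$ be a type of the largest size occurring in $\Psi$, and let $\sum\bar u_k$ be the component of type $I$ of the symbol of $\Psi$. It is annihilated by $x[\mathfrak p_K]$.

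\emph{Step 2. The degrees of the $\bar u_k$ are bounded.} For $i\ge0$ let $\varepsilon_i:\hat G^{x+I}\to\hat G^I$ be the identity of $U(\Vir_{\le-2})$ tensored with the transpose of $\phi\mapsto y^i\phi$. Thus $\varepsilon_i(x_{(n)}g)=\delta_{n,-1-i}\,g$ for $g\in G^I$.

Let $\bar u$ have degree $d$ and leading term $Q(T)$. By (\ref{comm}), $\varepsilon_0(x_{(n)}\bar u)$ is a polynomial of total degree at most $d$ in $m$ and the $L_{-j}$. Its part of total degree $d$ is the coefficient of $y^{-n-1}$ in
\begin{equation}\label{shift}
Q\bigl(T_j+m(j-1)y^{-j}\bigr).
\end{equation}
Suppose that $\bar u=\bar u_k$ has larger degree than all its predecessors. Since (\ref{rec}) holds for infinitely many $m$, the pole of (\ref{shift}) in $y$ has order at most $2K$. The part linear in $m$ shows that $Q$ involves only $T_2,\dots,T_{2K}$. Also, (\ref{shift}) has degree at most $K$ in $m$. The vectors $((j-1)y^{-j})_{2\le j\le2K}$ span $\C^{2K-1}$ as $y$ varies, so $d\le K(2K-1)$.

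Let $d$ now be the largest degree, and let $\Psi^{\rm top}$ be the part of $\sum\bar u_k$ of degree $d$. Interpret $T_j$ as the coefficient of $y^{j-2}$ in a polynomial. Then $\Psi^{\rm top}$ is a functional on $\operatorname{Sym}^d\C[y]\otimes N_\tau^I(Y)$.

\emph{Step 3. The Virasoro variables are supported at $0$ and $1$.} For $p\in\mathfrak p_K$, the part of degree $d-1$ of $\varepsilon_i(x[p]\sum\bar u_k)=0$ reads
$$\sum_j\bigl(m(j-1)-i\bigr)p_{j-1-i}\,\partial\Psi^{\rm top}/\partial T_j=0.$$
Compare the case $i=1$ with the case $i=0$ for the polynomial $yp$. We get
$$\sum_jp_{j-2}\,\partial\Psi^{\rm top}/\partial T_j=0.$$
So $\Psi^{\rm top}$ factors through $\operatorname{Sym}^d(\C[y]/\mathfrak p_K)$.

\emph{Step 4. The letters are supported at $0$ and $1$.} Let $\phi\in N^I_\tau(Y)$, and let $\sum'$ denote a sum over the variables of one letter. Then $\phi\sum'(y-z_i)^{-1}$ lies in $N_\tau^{x+I}(Y)$, since its order along $x+S$ is at least $m+\tau(S)-1$. Pairing it with the part of degree $d$ of $x[p]\sum\bar u_k$ shows that $\Psi^{\rm top}$ annihilates $\phi\sum'p(z_i)$.

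Let $\mathfrak a\subset R_I$ be the ideal generated by these sums, for $p\in\mathfrak p_K$. It vanishes only where every $z_i$ is $0$ or $1$. These points correspond to the decompositions $I=I_0+I_1$. The vectors $\cY_\mu(a,1)b$, with $a\in G^{I_1}$ and $b\in G^{I_0}$, extract the coefficients of the expansion of $\phi$ at such a point.

If enough of these coefficients vanish, the image of $\phi$ under (\ref{embed}) lies in a high power of $\mathfrak a$ times $\C[z_I]^{\oplus s}$. By the Artin--Rees lemma, $\phi\in\mathfrak aN_\tau^I(Y)$. Hence every functional annihilating $\mathfrak aN_\tau^I(Y)$ is a finite sum of vectors $\cY_\mu(a,1)b$.

Finally, a factor $L_{-j}$ applied to $a$ or to $b$ contributes to the leading term the Taylor coefficient of order $j-2$ at $y=1$ or $y=0$, respectively. By Steps 3 and 4, $\Psi^{\rm top}$ is therefore the leading term of a two-point vector of type $I$ and degree $d$. Subtract this vector from $\Psi$. The difference has the property in the statement, with a larger $K$. We conclude by induction on the size and the degree.
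\end{proof}

\section{Modules for $V$}

We can now determine the category $\Rep^b(V)$.

\begin{theorem}\label{main}
Let $\cC$ be a ribbon fusion category over $\C$, and let $c>1$. There is a simple self-contragredient vertex operator algebra $V$ of CFT type and central charge $c$ with the following properties.

{\rm(a)} The category $\Rep^b(V)$ is semisimple. Its simple objects are ordinary modules $M_Y$, indexed by the simple objects of $\cC$.

{\rm(b)} The intertwining operators of type $\binom{M_Y}{M_X\,M_{X'}}$ are parametrized by $\Hom(X\otimes X',Y)$, and all their products and iterates converge.

{\rm(c)} With the tensor product defined by intertwining operators and the twist $e^{2\pi iL_0}$, the category $\Rep^b(V)$ is ribbon equivalent to $\cC$.
\end{theorem}

\begin{proof}
Take $V$ as in Section 7. It is simple by Lemma \ref{inj}. Counting test letters gives
\begin{equation}\label{many}
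\dim V_m\ge m\sum_Y\dim(M_Y)_{<m}\quad\text{for integers }m\ge\beta+3.
\end{equation}
So every $M_Y$ satisfies (\ref{growth}).

We first make an observation. Let $\cY$ be a possibly logarithmic intertwining operator of type $\binom{M_Y}{N\,N'}$ such that every $\cY(w,1)w'$ is a two-point vector. By Lemma \ref{inj} it defines a linear map
$$\varrho:N\otimes N'\longrightarrow\bigoplus_{X,X'}M_X\otimes M_{X'}\otimes\Hom(X\otimes X',Y).$$
For $v\in V$ and $f\in\C[y^{\pm1},(y-1)^{-1}]$, let $v\otimes f$ act on both sides by the sum of its expansion at $1$ on the first factor and its expansion at $0$ on the second. By the Jacobi identity and Lemma \ref{inj}, $\varrho$ commutes with this action. The two expansions of $f$ can be prescribed independently to any order. Hence $\varrho$ commutes with the action of $V$ on each factor separately.

Now let $N\in\Rep^b(V)$, and let $N'$ be its contragredient. Let $\cY$ be the intertwining operator of type $\binom V{N\,N'}$ obtained from the module structure by the $S_3$-symmetry and the isomorphism $V'\cong V$. Fix $w\in N$ and $w'\in N'$. On the span of the test letters of weight $m$, consider the linear map
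$$x\longmapsto(x_{(n)}w,\ x_{(n)}w')_{n\ge K}.$$
By (\ref{growth}), for a suitable $K$ independent of $m$, its rank is at most $2A\dim V_{<m}$. So it has a kernel when $m>2A$. By the commutator formula and Proposition \ref{two}, $\cY(w,1)w'$ is a two-point vector.

If $w\ne0$, then $\cY(w,1)\ne0$. The observation therefore shows that the homomorphisms $N\to M_X$ separate the points of $N$. Each $\Hom_V(N,M_X)$ is finite-dimensional, because $s$ independent homomorphisms give a surjection onto $M_X^{\oplus s}$. Thus $N$ embeds in a finite direct sum of the $M_X$. This proves (a).

Next let $\cY$ be any intertwining operator of type $\binom{M_Y}{M_X\,M_{X'}}$. By Lemma \ref{poles}(a) and Proposition \ref{two}, the observation applies to it. By Schur's lemma, $\varrho(a\otimes b)=a\otimes b\otimes\mu$ for a unique $\mu$. Hence $\cY=\cY_\mu$. Convergence was established in Section 5, and (b) follows.

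By (a) and (b), the $P(z)$-tensor product of $M_X$ and $M_{X'}$ exists in $\Rep^b(V)$ and equals $\bigoplus_Y\Hom(X\otimes X',Y)^*\otimes M_Y$. The associativity isomorphism of [HLZ] is characterized by the requirement that it turn products of intertwining operators into iterates. The braiding is characterized by analytic continuation along a half turn. All these products and iterates are expansions of the sections (\ref{prod}). By (\ref{fact}) and the definition of the local systems, the associativity and braiding of $\cC$ meet these requirements. Finally, $e^{2\pi iL_0}=\theta_Y$ on $M_Y$. This proves (c).
\end{proof}

\begin{coro}
Every modular tensor category over $\C$, and in particular the Drinfeld center of every spherical fusion category, is ribbon equivalent to $\Rep^b(V)$ for a simple self-contragredient vertex operator algebra $V$ of CFT type. \qed
\end{coro}

\begin{rem}
By (\ref{many}), the dimensions of the $V_m$ grow at least factorially, so $V$ is not $C_2$-cofinite. We make no assertion about modules which grow faster than (\ref{growth}) allows. The central charge is any real number greater than $1$. Thus the relation between $c$ and the Gauss sum of $\cC$, which holds for strongly rational algebras, does not follow from the structure of $\Rep^b(V)$ alone.
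\end{rem}

\end{document}
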